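\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Hyperbolicity beyond the first bifurcation]{Hyperbolicity beyond
the first bifurcation\\ of the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the H\'enon family with any fixed Jacobian $b>0$, the
area-preserving case included, and study the parameters just past the
first bifurcation $a^*$ of the horseshoe. We prove that uniformly
hyperbolic parameters have positive lower Lebesgue density there. These
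maps are horseshoes in $\C^2$, and their real parts fall into infinitely
many conjugacy classes, as conjectured by Hubbard. The proof shows that
the complex bifurcation locus is asymptotically described at $a^*$ by the
arithmetic sum of two Cantor sets, and that this sum has gaps at all scales.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about the \emph{return} of uniform hyperbolicity after the
H\'enon horseshoe has been destroyed.

\subsection{The H\'enon family}
We fix a real number $b>0$ and consider the maps
\[
f_a(x,y)=(x^2-a-by,\;x),\qquad a\in\C,
\]
of $\C^2$, whose Jacobian is $b$. Let $K_a\subset\C^2$ be the compact set
of points with bounded full orbit. For real $a$ we put
$K_a^{\R}=K_a\cap\R^2$. We call $f_a$ a \emph{complex horseshoe} if $K_a$
is uniformly hyperbolic and $f_a|K_a$ is conjugate to the full shift on two
symbols. \emph{Real horseshoes} are defined in the same way using
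$K_a^{\R}$.

\subsection{Beyond the boundary of hyperbolicity}

\subsubsection{Background}
For large real $a$ the map $f_a$ is a real horseshoe \cite{DN79}. It
remains one as $a$ decreases, until a homoclinic tangency appears inside
$K_a^{\R}$ at a parameter $a^*=a^*(b)$. For small Jacobian this was proved
by Bedford and Smillie \cite{BS06a}, and by Cao, Luzzatto and Rios
\cite{CLR08} for all $C^2$ H\'enon-like families. Arai and Ishii
\cite{AI18} proved it for every Jacobian. These works describe the maps
with $a\ge a^*$. We ask how often hyperbolicity occurs for $a<a^*$.

\subsubsection{Hyperbolic plateaus}
Davis, MacKay and Sannami \cite{DMS91} observed numerically some
intervals of hyperbolicity below $a^*$ in the area-preserving family.
Arai \cite{Ara07} established a number of such \emph{plateaus} by computer,
and their dynamics was studied further in \cite{Fro10,Men11}. Verifications
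of this kind give finitely many plateaus.

A related conjecture concerns the real forms of the complex horseshoe.
Following \cite{BS06b}, a real parameter is of \emph{type 3} if $f_a$ is a
complex horseshoe and $K_a^{\R}$ is neither empty nor all of $K_a$. As
recorded in \cite[\S1]{Ara16}, Hubbard conjectured that such parameters
exist, and moreover that they form infinitely many classes with mutually
different real dynamics. Arai \cite{Ara16} proved existence by exhibiting
four intervals of type 3. He also showed that the monodromy group of the
horseshoe locus is infinite, but this does not produce further real
parameters.

\subsubsection{Unfolding tangencies}
Palis and Takens \cite{PT87} proved that hyperbolicity has full density in
the generic unfolding of a first tangency outside a horseshoe of dimension
less than one. Rios \cite{Rio01} obtained an analogue for certain model
families with a tangency inside the horseshoe, again assuming small
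dimension. For strongly dissipative H\'enon-like families, Takahasi
\cite{Tak12} proved that $a^*$ is a full density point of parameters for
which almost every orbit escapes. That property does not imply uniform
hyperbolicity. Our main result requires neither small dimension nor strong
dissipation.

\begin{theorem}\label{thm:real}
For every $b>0$ there are intervals $I_k\subset(-\infty,a^*)$, converging
to $a^*$, with the following properties.
\begin{enumerate}
\item Every $a\in I_k$ is of type 3. In particular $K_a^{\R}$ is a
uniformly hyperbolic set of saddle type.
\item The union of the $I_k$ has positive lower density at $a^*$:
\[
\liminf_{r\to0}\frac1r\,
\operatorname{Leb}\Big((a^*-r,a^*)\cap\bigcup_k I_k\Big)>0 .
\]
\item The topological entropy of $f_a|K_a^{\R}$ is a constant
$h_k<\log2$ on $I_k$, and $h_k\to\log2$. Hence the type 3 parameters
realize infinitely many topological conjugacy classes of real dynamics.
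\end{enumerate}
\end{theorem}

Thus Hubbard's conjecture on the real dynamics holds within each slice of
constant positive Jacobian. For $b=1$ we obtain infinitely many hyperbolic
plateaus of the area-preserving H\'enon family. In particular, the
parameters below $a^*$ without elliptic periodic points have positive lower
density at $a^*$.

\begin{remark*}
We do not treat $b<0$, nor the companion conjecture on the surjectivity of
the monodromy. Our proof uses the theorem of \cite{AI18}, which is
computer-assisted. The arguments given here involve no machine computation.
\end{remark*}

\subsection{Basic definitions}\label{defs}

\subsubsection{Hyperbolicity and bounded tangent orbits}
A compact invariant set is \emph{uniformly hyperbolic} if the tangent
bundle over it is the sum of two continuous invariant subbundles,
contracted at a uniform exponential rate by $Df_a$ and by $Df_a^{-1}$
respectively. A \emph{bounded tangent orbit} of $f_a$ is a sequence
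$\xi_i=Df_a^i(\xi_0)$, $i\in\Z$, where $\xi_0$ is a non-zero vector of
$\C^2$ based at a point of $K_a$ and $\sup_i\|\xi_i\|<\infty$. If $K_a$ is
uniformly hyperbolic there is no such sequence.

\subsubsection{The horseshoe locus}
Let $\cH\subset\C$ be the set of $a$ for which $f_a$ is a complex
horseshoe. Locally in $a$, the set $K_a$ is the maximal invariant set of a
fixed large bidisc and lies in its interior. So $\cH$ is open, by
structural stability. We denote by $\cH^0$ the component of $\cH$
containing $(a^*,\infty)$.

\subsubsection{Two Cantor sets}
Write $f=f_{a^*}$ and $K=K_{a^*}$. Let $q=(\beta,\beta)$ be the fixed point
of $f$ with the larger coordinate. It is a saddle with eigenvalues
$\lambda>1>\mu>0$, and
\[
\lambda+\mu=2\beta,\qquad\lambda\mu=b.
\]
Let $\psi^u,\psi^s\colon\C\to\C^2$ be the parametrizations of $W^u(q)$ and
$W^s(q)$ such that $f\psi^u(t)=\psi^u(\lambda t)$ and
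$f\psi^s(t)=\psi^s(\mu t)$, with first coordinates $\beta-t+O(t^2)$. Set
\[
K^u=\{t:\psi^u(t)\in K\},\qquad K^s=\{t:\psi^s(t)\in K\}.
\]
These closed sets contain $0$ and satisfy $\lambda K^u=K^u$ and
$\mu K^s=K^s$. We shall see that both lie in $[0,\infty)$.

\subsection{A complex version}
Theorem \ref{thm:real} comes from a description of the complex parameter
plane near $a^*$. It is an analogue of Tan Lei's theorem \cite{Tan90} on
the similarity between the Mandelbrot set and Julia sets.

\begin{theorem}\label{thm:complex}
For every $b>0$ there are a holomorphic function $v$ near $a^*$, with an
isolated zero at $a^*$, and a constant $B>0$, such that the set
\[
\Sigma=K^u+BK^s\subset[0,\infty)
\]
has the following properties.
\begin{enumerate}
\item As $a\to a^*$ outside $\cH^0$, we have
$\dist(v(a),\Sigma)=o(|v(a)|)$.
\item As $t\to0$ in $\Sigma$, there are parameters $a\to a^*$ with
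$v(a)=t+o(t)$ for which $f_a$ has a homoclinic tangency.
\end{enumerate}
Moreover, there are $\eta>0$ and radii $r_k\to0$ with
$\inf_k r_{k+1}/r_k>0$ such that $\cH^0$ contains all the annuli
\[
\mathcal A_k=\{a\in\C:\ r_k\le|a-a^*|\le(1+\eta)r_k\}.
\]
\end{theorem}

By (1), the complement of $\cH^0$ is tangent at $a^*$ to finitely many
half-lines. So complex horseshoes have full Lebesgue density at $a^*$ in
$\C$.

\subsection{Overview of the paper}
The main idea is the recovery mechanism of Cao, Luzzatto and Rios
\cite{CLR08}. An unstable curve crossing the fold carries a critical point.
At distance $y$ from it, the tangent vector has a component of order $y$
transverse to the contracting direction. If the point then lands at
distance $|U|$ from $W^s(q)$, the passage near $q$ multiplies this
component by about $1/|U|$. In \cite{CLR08} all critical values lie on or
beyond $W^s(q)$, so that $|U|\lesssim y^2$ and expansion is recovered.

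For $a<a^*$ some critical values are on the wrong side of $W^s(q)$.
However, recovery can only fail if $|y|\lesssim|U|$. In that case the
critical value is within $O(|U|^2)$ of a bounded orbit, and we show that
this forces $v(a)$ to be close to $\Sigma$. The use of arithmetic sums of
Cantor sets in this context goes back to Palis and Takens \cite{PT87}. In
place of the small Jacobian estimates of \cite{CLR08} we use a limiting
argument with bounded tangent orbits. These were used to detect
hyperbolicity of H\'enon maps by Arai \cite{Ara07}.

In Section \ref{sec:boundary} we study the map at $a^*$. We identify its
bounded tangent orbits and find large gaps in $K^u$ and $K^s$. In Section
\ref{sec:local} we introduce coordinates near $q$ and define the critical
value $v(a)$. In Section \ref{sec:hyp} we prove the recovery estimate and
the two theorems.

\section{The map at the first bifurcation}\label{sec:boundary}

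Orbits of $f_a$ correspond to solutions of
\begin{equation}\label{rec}
x_{i+1}+bx_{i-1}=x_i^2-a .
\end{equation}
The substitution $X_i=x_{-i}/b$ conjugates $f_a^{-1}$ to the map with
Jacobian $1/b$ and parameter $a/b^2$. It exchanges $K^u$ and $K^s$, up to
positive factors, and preserves the statements of both theorems. From now
on we therefore assume
\[
0<b\le1 .
\]
The letter $C$ denotes positive constants which may depend on $b$.

\subsection{Known results}
We shall use the following facts.
\begin{itemize}
\item[(F1)] \cite{AI18} For real $a$, the map $f_a$ is a real horseshoe if
and only if $a>a^*$. The entropy of $f_a|K_a^{\R}$ equals $\log2$ if and
only if $a\ge a^*$.
\item[(F2)] \cite{BLS93} For $a\ge a^*$ we have $K_a\subset\R^2$. The
parameters of transverse homoclinic points of $q$ are dense in $K^u$ and in
$K^s$. (In general they are dense in the boundaries of these sets in $\C$;
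see also \cite[\S5]{DL15}. Here both sets are real.)
\item[(F3)] \cite{BS04} Every periodic point of $f$ is a saddle. The
unstable eigenvalue of a fixed point has modulus at least $2$.
\item[(F4)] \cite{BS02,BS04} The map $f$ is quasi-expanding and
quasi-contracting, with a finite singular set. Explicitly, there are
$\kappa>1$, a finite set $\mathcal C$ of saddles, and a compact family
$\Psi^u$ of entire curves $\psi\colon\C\to\C^2$ with
$\{\psi(0):\psi\in\Psi^u\}=K$, such that:
\begin{itemize}
\item[(a)] $\psi'(0)\ne0$ unless $\psi(0)\in\mathcal C$;
\item[(b)] each $\psi\in\Psi^u$ is the term $\psi_0$ of a sequence
$(\psi_n)_{n\in\Z}$ in $\Psi^u$ with
$f\psi_n(\zeta)=\psi_{n+1}(\ell_n\zeta)$ and $|\ell_n|\ge\kappa$.
\end{itemize}
There is a family $\Psi^s$ with the same properties for $f^{-1}$.
\item[(F5)] \cite{BS04,AI18} The tangencies between stable and unstable
manifolds of periodic points of $f$ form exactly one orbit $\mathcal T$,
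which is homoclinic to $q$.
\end{itemize}

\subsection{Bounded tangent orbits}

\begin{proposition}\label{prop:bounded}
Every bounded tangent orbit of $f$ is based on $\mathcal T$ and is tangent
to $W^u(q)$.
\end{proposition}

\begin{proof}
Let $\xi$ be a non-zero vector at $z\in K$ with bounded orbit. Then $z$ is
not a saddle, so $z\notin\mathcal C$. Choose $\psi\in\Psi^u$ with
$\psi(0)=z$ and put $e=\psi'(0)\ne0$. By (F4), for $n\ge0$,
\begin{equation}\label{qe}
\|Df^{-n}e\|\le C\kappa^{-n},\qquad
\|Df^ne\|\ge\kappa^n\|\psi_n'(0)\| .
\end{equation}
Since $b\le1$,
\[
|\det(\xi,e)|\le|\det(Df^{-n}\xi,Df^{-n}e)|\longrightarrow0 .
\]
So $\xi$ is parallel to $e$, and \eqref{qe} gives $\psi_n'(0)\to0$ as
$n\to+\infty$. By compactness of $\Psi^u$ and (F4)(a), the $\omega$-limit
set of $z$ lies in $\mathcal C$. Hence $z$ belongs to the stable manifold
of a saddle, and $\xi$ is tangent to that manifold because its forward
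orbit is bounded.

Now choose $\phi\in\Psi^s$ with $\phi(0)=z$. The vector $\phi'(0)\ne0$ is
contracted in forward time, so it too is tangent to this stable manifold
and is parallel to $\xi$. The second inequality of \eqref{qe}, for
$f^{-1}$, shows in the same way that $z$ lies on the unstable manifold of a
saddle and that $\xi$ is tangent to it. We conclude by (F5).
\end{proof}

\subsection{Gaps}

\begin{proposition}\label{prop:gaps}
The sets $K^u$ and $K^s$ lie in $[0,\infty)$. There are $t_u,t_s>0$ and
$g_u,g_s>1$ such that
\[
K^u\cap(t_u,g_ut_u)=\emptyset,\qquad K^s\cap(t_s,g_st_s)=\emptyset,
\qquad (g_u-1)(g_s-1)>\lambda .
\]
\end{proposition}

We split the proof into three lemmas.

\begin{lemma}\label{lem:beta}
We have $\beta\ge2+5b/4$.
\end{lemma}

\begin{proof}
The other fixed point is $(\alpha,\alpha)$ with
$\alpha=1+b-\beta\le(1+b)/2\le1$. Its unstable eigenvalue $\nu$ is real and
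satisfies $\nu+b/\nu=2\alpha$. By (F3), $|\nu|\ge2$, so
$|\alpha|\ge1+b/4$. Hence $\alpha\le-1-b/4$.
\end{proof}

In the variables $d_i=\beta-x_i$, equation \eqref{rec} at $a=a^*$ reads
\begin{equation}\label{drec}
d_{i+1}+bd_{i-1}=d_i(2\beta-d_i).
\end{equation}
Orbits in $K$ are real by (F2). For such an orbit, $R=\sup|x_i|$ satisfies
$R^2\le a^*+(1+b)R$, so that $R\le\beta$. Thus
\begin{equation}\label{range}
0\le d_i\le2\beta\quad\text{for every orbit in }K.
\end{equation}
The orbit of $\psi^u(t)$ has $t=\lim_{k\to\infty}\lambda^kd_{-k}$, and that
of $\psi^s(t)$ has $t=\lim_{k\to\infty}\mu^{-k}d_k$. Therefore
$K^u,K^s\subset[0,\infty)$. We now put
\[
\chi=\frac{2\beta}{\beta^2-b},\qquad
\sigma_u=\sqrt{1-\chi},\qquad\sigma_s=\sqrt{1-b\chi}.
\]
Lemma \ref{lem:beta} gives $\beta(\beta-2)>b$, that is, $\chi<1$.

\begin{lemma}\label{lem:ratio}
The sets $K^u$ and $K^s$ have gaps with ratios
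\[
g_u=\frac{1+\sigma_u}{1-\sigma_u},\qquad
g_s=\frac{1+\sigma_s}{1-\sigma_s}.
\]
\end{lemma}

\begin{proof}
The function $\Phi(s)=\beta-\sqrt{\beta^2-s}$ is increasing and convex on
$[0,\beta^2]$, and $\Phi(0)=0$. For $0\le e\le\beta$, the inequality
$\Phi(s)\le e$ is equivalent to $s\le e(2\beta-e)$. Put
$L=2\sqrt{\beta^2-b}$ and note that $L\le2\beta-b/\beta$.

\emph{The unstable manifold.} Given $d_0=d\in[0,2\beta]$, we solve
\begin{equation}\label{past}
d_{-k}=\Phi(d_{-k+1}+bd_{-k-1}),\qquad k\ge1,
\end{equation}
by iteration, starting from $d_{-k}=0$ for all $k\ge1$. The iteration
preserves the bounds $0\le d_{-k}\le d\beta^{-k}$. Indeed, if
$e=d\beta^{-k}$ then $e\le2$, and the argument of $\Phi$ is at most
$e(\beta+b/\beta)$. This is at most $e(2\beta-e)$, because
$\beta\ge2+b/\beta$ by Lemma \ref{lem:beta}.

The iterates therefore increase to a solution of \eqref{past}. This is the
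past of an orbit on $W^u(q)$, with parameter $t(d)=\lim\lambda^kd_{-k}$.
Every iterate is a convex function of $d$ vanishing at $0$, so the same is
true of $t(d)$. Also $t(d)>0$ for $d>0$. Consequently $t$ is continuous on
$(0,2\beta)$ and $t(d)/d$ is non-decreasing.

By \eqref{drec} and the bound $d_{-1}\le d/\beta$, the next term of the
orbit satisfies $d_1\ge d(L-d)$. This exceeds $2\beta$ when $d$ is strictly
between
\[
d^\pm=\tfrac12L(1\pm\sigma_u).
\]
By \eqref{range}, $K^u$ is disjoint from $(t(d^-),t(d^+))$, and
$t(d^+)/t(d^-)\ge d^+/d^-=g_u$.

\emph{The stable manifold.} In the same way we solve
$d_k=\Phi(d_{k+1}+bd_{k-1})$ for $k\ge1$, with $d_0=d$. This time the bounds
$0\le d_k\le d(b/\beta)^k$ are preserved. Indeed,
$e=d(b/\beta)^k\le2b$, the argument of $\Phi$ is again at most
$e(\beta+b/\beta)$, and $\beta\ge2b+b/\beta$. We obtain an orbit on
$W^s(q)$ whose parameter is a convex function of $d$, vanishing only at
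$0$. It satisfies $bd_{-1}\ge d(L-d)$. So $d_{-1}>2\beta$ when $d$ is
strictly between $\frac12L(1\pm\sigma_s)$, and we conclude as before.
\end{proof}

\begin{lemma}\label{lem:product}
These ratios satisfy $(g_u-1)(g_s-1)>2\beta$.
\end{lemma}

\begin{proof}
Put $H(\sigma)=\sigma(1+\sigma)$. Then
\[
\frac{(g_u-1)(g_s-1)}{2\beta}
=\frac{2H(\sigma_u)H(\sigma_s)}{b\beta\chi^2}
\ge\frac12\cdot\frac{H(\sigma_u)}b\cdot H(\sigma_s)\cdot
\Big(\beta-\frac{2b}\beta\Big).
\]
Each factor on the right increases with $\beta$, so we may estimate them at
$\beta=2+5b/4$. There
\[
\sigma_u^2=\frac{b(24+25b)}{64+64b+25b^2}\ge0.32\,b,
\]
since the concave function $3.52+4.52b-8b^2$ is positive at $b=0$ and
$b=1$. With $x=1-b\in[0,1]$ it follows that
\[
\sigma_s^2\ge1-b+0.32b^2\ge0.32+0.36x .
\]
We have $b^{-1/2}\ge1+x/2$ by convexity,
$\sqrt{0.32+0.36x}\ge0.565+0.25x$ by concavity, and $b/\beta\le4/13$. Hence
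\[
\frac{H(\sigma_u)}b\ge0.885+0.28x,\qquad
H(\sigma_s)\ge0.885+0.6x,\qquad
\beta-\frac{2b}\beta\ge2.63-1.25x .
\]
The product of these three positive affine functions is log-concave on
$[0,1]$, so its minimum is attained at an endpoint. It exceeds $2.05$ at
$x=0$ and $2.38$ at $x=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gaps}]
Combine Lemmas \ref{lem:ratio} and \ref{lem:product} with $\lambda<2\beta$.
\end{proof}

\begin{corollary}\label{cor:sum}
For every $B>0$ there are $\eta_0>0$ and numbers $\tau_k$ with
$C^{-1}\mu^k\le\tau_k\le C\mu^k$ such that $K^u+BK^s$ is disjoint from all
the intervals $(\tau_k,(1+\eta_0)\tau_k)$, $k\ge1$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:gaps} we can choose a compact interval
\[
J=[\rho,\lambda\rho]\subset\big((g_u-1)^{-1},\,g_s-1\big).
\]
Put $s_k=Bt_s\mu^k$, and choose $j\in\Z$ such that
$\rho_k=\lambda^jt_u/s_k$ lies in $J$. Then $BK^s$ misses $(s_k,g_ss_k)$
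and $K^u$ misses $(\rho_ks_k,g_u\rho_ks_k)$. Both sets lie in $[0,\infty)$.
So an element of their sum is either at most $\tau_k=(1+\rho_k)s_k$ or at
least $\min(g_s,g_u\rho_k)\,s_k$. The continuous function
$\min(g_s,g_ux)/(1+x)$ is greater than $1$ on $J$, which gives $\eta_0$.
\end{proof}

\section{Local coordinates and the critical value}\label{sec:local}

\subsection{Passing near the fixed point}
For $a$ close to $a^*$, let $q_a$, $\lambda(a)$, $\mu(a)$ be the
continuations of $q,\lambda,\mu$. There are holomorphic coordinates $(u,w)$
centred at $q_a$, depending holomorphically on $a$ and real for real $a$,
in which
\begin{equation}\label{normal}
f_a(u,w)=\big(\lambda(a)\,u\,(1+O(uw)),\ \mu(a)\,w\,(1+O(uw))\big).
\end{equation}
This normal form is standard; compare \cite[\S4]{DL15}. To obtain it,
straighten the two local invariant manifolds and linearize $f_a$ on each.
The map becomes $(\lambda(a)uP,\mu(a)wQ)$ with $P(u,0)=Q(0,w)=1$. Then
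multiply $u$ by $\prod_{i\ge0}P(0,\mu(a)^iw)$ and divide $w$ by
$\prod_{i\ge1}Q(\lambda(a)^{-i}u,0)$. We normalize so that, for $a=a^*$,
the points $(t,0)$ and $(0,t)$ are $\psi^u(t)$ and $\psi^s(t)$.

Fix $\theta<1$ and a small bidisc $\Delta=\{|u|,|w|\le r\}$ on which $f_a$
multiplies $|u|$ by at least $\theta^{-1}$ and $|w|$ by at most $\theta$.
The components of a tangent vector are denoted by $(du,dw)$.

\begin{lemma}\label{lem:passage}
The following hold uniformly for $a$ near $a^*$.
\begin{enumerate}
\item If $(u_i,w_i)_{0\le i\le k}$ is an orbit segment in $\Delta$, then as
$k\to\infty$
\[
u_k=\lambda(a)^ku_0(1+o(1)),\qquad w_k=\mu(a)^kw_0(1+o(1)).
\]
\item Let $\xi=(du,dw)$ be a vector at $(u,w)\in\Delta$. If all its forward
iterates have norm at most $M$, then $|du|\le CM|u|$. If all its backward
iterates have norm at most $M$, then $|dw|\le CM|w|$.
\end{enumerate}
\end{lemma}

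\begin{proof}
Along such a segment $|u_i|\le r\theta^{k-i}$ and $|w_i|\le r\theta^i$.
Thus $\sum|u_iw_i|\le(k+1)r^2\theta^k$, and (1) follows from
\eqref{normal}.

For (2), suppose first that $u=u_0\ne0$. Let $k$ be the last time before
the orbit leaves $\Delta$, so that $|u_k|\ge r/C$. Taking logarithmic
derivatives in \eqref{normal} gives
\[
\Big|\frac{du_k}{u_k}-\frac{du_0}{u_0}\Big|
\le C\sum_{i<k}\big(|u_i||dw_i|+|w_i||du_i|\big)\le CM .
\]
Since $|du_k/u_k|\le CM$, the bound follows. If $u=0$ then
$du_i=\lambda(a)^idu_0$ for all $i\ge0$, so $du_0=0$. The backward
statement is symmetric, as $f_a^{-1}$ has the same form.
\end{proof}

Let $s\in(0,r)$ be the parameter in $K^u$ of a transverse homoclinic point.
This point persists for $a$ near $a^*$. By the inclination lemma and Lemma
\ref{lem:passage}(1), for large $j$ the manifold $W^s(q_a)$ contains a
graph over $\{|w|<r\}$, holomorphic in $a$, of the form
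\begin{equation}\label{sgraph}
u=\lambda(a)^{-j}s\,(1+o(1)).
\end{equation}
Here $o(1)$ tends to $0$, uniformly in $w$, as $j\to\infty$ and $a\to a^*$.
Likewise, a transverse homoclinic parameter $s'\in K^s\cap(0,r)$ gives
graphs in $W^u(q_a)$ over $\{|u|<r\}$ of the form
\begin{equation}\label{ugraph}
w=\mu(a)^{i}s'\,(1+o(1)).
\end{equation}

\subsection{The critical point}
Choose points $z^-=(u^-,0)$ and $z^+=(0,w^+)$ of $\mathcal T$ in the
interior of $\Delta$, with $f^N(z^-)=z^+$. Near $z^-$ write
\[
f_a^N(u,w)=\big(U(u,w,a),\,W(u,w,a)\big).
\]
At $(u^-,0,a^*)$ we have $U=\partial_uU=0$. Since $f^N$ is a
diffeomorphism, the real number
\[
B=-\partial_wU(u^-,0,a^*)
\]
is not zero. The manifolds $W^u(q)$ and $W^s(q)$ have no arc in common,
because their intersection is contained in $K\subset\R^2$. So we can write
$U(u,0,a^*)=A(u-u^-)^\ell+\cdots$ with $A\ne0$ real and $\ell\ge2$.

\begin{lemma}\label{lem:signs}
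We have $\ell=2$, $A>0$ and $B>0$.
\end{lemma}

\begin{proof}
Take $a=a^*$. By Rouch\'e's theorem, the image under $f^N$ of the axis
$w=0$ meets the graph \eqref{sgraph} at $\ell$ points, which correspond to
the solutions of $A(u-u^-)^\ell=\lambda^{-j}s(1+o(1))$. These points are
homoclinic, hence real by (F2). This forces $\ell=2$ and $A>0$. Similarly,
the image of the graph \eqref{ugraph} meets the axis $u=0$ where
$A(u-u^-)^2=B\mu^is'(1+o(1))$. These points are also real, so $B>0$.
\end{proof}

For $a$ near $a^*$ the function $u\mapsto U(u,0,a)$ therefore has a unique
\emph{critical point} $c(a)$ near $u^-$, which is holomorphic in $a$. We
define the \emph{critical value} and the set $\Sigma$ by
\[
v(a)=U(c(a),0,a),\qquad\Sigma=K^u+BK^s .
\]
A zero of $v$ is a parameter with a homoclinic tangency. So $v(a^*)=0$,
while $v(a)\ne0$ for real $a>a^*$. Hence there are $\gamma>0$ and $m\ge1$
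with
\begin{equation}\label{order}
|v(a)|=\gamma|a-a^*|^m(1+o(1)).
\end{equation}
We shall not need to know that $m=1$. As $(u,w,a)\to(u^-,0,a^*)$,
\begin{align}
U&=v(a)+(A+o(1))(u-c(a))^2-(B+o(1))\,w,\label{fold}\\
\partial_uU&=(2A+o(1))(u-c(a))+O(|w|).\label{angle}
\end{align}
Finally, \eqref{order} has the following consequence. If $\delta\to0$,
$|v(a)|=O(\delta)$ and $0\le k=O(\log(1/\delta))$, then $k|a-a^*|\to0$, and
so
\begin{equation}\label{drift}
\lambda(a)^k/\lambda^k\to1,\qquad\mu(a)^k/\mu^k\to1 .
\end{equation}

\section{Hyperbolicity estimates}\label{sec:hyp}

\subsection{Recovery of expansion}

\begin{proposition}\label{prop:key}
Let $a_n\to a^*$, $a_n\ne a^*$, and suppose that each $f_{a_n}$ has a
bounded tangent orbit. Then $\dist(v(a_n),\Sigma)=o(|v(a_n)|)$.
\end{proposition}

\begin{proof}
It is enough to prove that every subsequence has a further subsequence with
this property, so we pass to subsequences freely.

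\subsubsection*{The vector is largest near the tangency}
Shift and rescale each bounded tangent orbit so that its term of index $0$
has norm $1$ and all its terms have norm at most $2$. The sets $K_{a_n}$
are uniformly bounded. So a subsequence converges, term by term, to a
bounded tangent orbit of $f$. By Proposition \ref{prop:bounded} the limit
is based on $\mathcal T$ and is tangent to $W^u(q)$.

After a further shift by a fixed number of iterates, and a bounded
rescaling, we obtain points $(u_n,w_n)\in K_{a_n}$ converging to $z^-$ and
vectors $\xi_n=(1,dw_n)$ at these points, all of whose iterates have norm
at most $C$. Put
\[
U_n=U(u_n,w_n,a_n),\qquad\delta_n=\max(|U_n|,|w_n|)\to0 .
\]

\subsubsection*{The point is very close to the critical point}
We apply Lemma \ref{lem:passage}(2) backwards to $\xi_n$ and forwards to
$Df_{a_n}^N\xi_n$. This gives
\[
|dw_n|\le C|w_n|,\qquad|\partial_uU+\partial_wU\,dw_n|\le C|U_n| .
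\]
Hence $|\partial_uU|\le C\delta_n$, and \eqref{angle} gives
$|u_n-c(a_n)|\le C\delta_n$. The quadratic term in \eqref{fold} is then
$O(\delta_n^2)$, so that
\begin{equation}\label{sum}
v(a_n)=U_n+Bw_n+o(\delta_n).
\end{equation}
In particular $|v(a_n)|\le C\delta_n$, and $\delta_n>0$.

\subsubsection*{The two terms are close to the two Cantor sets}
We claim that
\begin{equation}\label{close}
\dist(U_n,K^u)=o(\delta_n),\qquad\dist(w_n,K^s)=o(\delta_n).
\end{equation}
Suppose that $\dist(U_n,K^u)\ge\varepsilon\delta_n$ along a subsequence.
Since $0\in K^u$, we have $|U_n|\ge\varepsilon\delta_n$. Follow the orbit
of $f_{a_n}^N(u_n,w_n)$ until the last time $k_n$ before it leaves
$\Delta$. Then $k_n\to\infty$ and $k_n=O(\log(1/\delta_n))$. By Lemma
\ref{lem:passage}(1) and \eqref{drift}, the point reached is
\[
\big(\lambda^{k_n}U_n(1+o(1)),\ o(1)\big),
\]
and the modulus of its first coordinate is between $r/C$ and $r$. This
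point lies in $K_{a_n}$, so every limit of such points lies in
$K\cap\{w=0\}$. Therefore $\dist(\lambda^{k_n}U_n,K^u)\to0$. As
$\lambda K^u=K^u$, we get
\[
\dist(U_n,K^u)=o(\lambda^{-k_n})=o(\delta_n),
\]
a contradiction. The same argument for the backward orbit of $(u_n,w_n)$
proves the second estimate in \eqref{close}.

\subsubsection*{There is no cancellation}
By \eqref{sum} and \eqref{close},
\[
v(a_n)=s_n+Bs_n'+o(\delta_n),\qquad s_n\in K^u,\quad s_n'\in K^s,
\]
where $\max(s_n,s_n')=\delta_n(1+o(1))$. The numbers $s_n$, $s_n'$ are
non-negative and $B>0$. Hence $|v(a_n)|\ge\delta_n/C$, and the error term
is $o(|v(a_n)|)$.
\end{proof}

\subsection{Uniform hyperbolicity on $K_a$}
We use the following theorem of Sacker and Sell \cite{SS74,SS76}. Suppose
that a continuous invertible linear cocycle over a homeomorphism of a
compact metric space has no non-zero bounded orbit. Then it is uniformly
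hyperbolic over each minimal set. If moreover the stable dimension is the
same over all minimal sets, it is uniformly hyperbolic over the whole
space. The next lemma is a version of an argument in \cite[\S2]{Ara16}.

\begin{lemma}\label{lem:continue}
Let $\mathcal S\subset\C$ be a connected set which meets $\cH^0$. If no
$f_a$ with $a\in\mathcal S$ has a bounded tangent orbit, then
$\mathcal S\subset\cH^0$.
\end{lemma}

\begin{proof}
Since $\cH^0$ is open, it suffices to show that a parameter
$a\in\mathcal S\cap\overline{\cH^0}$ belongs to $\cH^0$. Every minimal
subset of $K_a$ is uniformly hyperbolic. If its stable bundle had complex
dimension $2$ or $0$, it would be a periodic sink or source. Such an orbit
would persist for nearby parameters in $\cH^0$. This is impossible, because
it would be isolated in the set of bounded orbits. So the stable dimension
is always one, and $K_a$ is uniformly hyperbolic. By structural stability,
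$f_a|K_a$ is conjugate to the nearby horseshoes. Thus $a\in\cH$, and hence
$a\in\cH^0$.
\end{proof}

\subsection{The complex parameter plane}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
We begin with the last statement.

\subsubsection*{The annuli}
With $\tau_k$ and $\eta_0$ as in Corollary \ref{cor:sum}, let
\[
\mathcal A_k=\big\{a:\ (1+\eta_0/3)\tau_k\le\gamma|a-a^*|^m
\le(1+2\eta_0/3)\tau_k\big\}.
\]
The ratio of the two radii does not depend on $k$, and the inner radius is
comparable to $\mu^{k/m}$. Since $\Sigma\subset[0,\infty)$, \eqref{order}
gives
\[
\dist(v(a),\Sigma)\ge\dist(|v(a)|,\Sigma)\ge\eta_0\tau_k/4
\]
for $a\in\mathcal A_k$ and large $k$. The right-hand side is comparable to
$|v(a)|$. By Proposition \ref{prop:key}, for large $k$ no parameter in
$\mathcal A_k$ has a bounded tangent orbit. The annulus $\mathcal A_k$ is
connected and meets $(a^*,\infty)\subset\cH^0$. Lemma \ref{lem:continue}
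gives $\mathcal A_k\subset\cH^0$. We discard the finitely many remaining
indices.

\subsubsection*{Statement (1)}
Fix $\varepsilon\in(0,1)$. By Proposition \ref{prop:key} there is a
punctured neighbourhood $\mathcal U$ of $a^*$ in which no parameter
satisfying
\begin{equation}\label{far}
\dist(v(a),\Sigma)\ge\varepsilon|v(a)|
\end{equation}
has a bounded tangent orbit. We may assume that $v$ is a finite covering
from $\mathcal U$ onto a punctured round disc centred at $0$.

Let $a\in\mathcal U$ satisfy \eqref{far}. Move $v(a)$ along its circle
about $0$, away from the positive axis, until it reaches the negative axis.
Then move it along the negative axis towards $0$. Since
$0\in\Sigma\subset[0,\infty)$, condition \eqref{far} holds along this path.
Its lift to $\mathcal U$ starting at $a$ tends to $a^*$, and so meets some
$\mathcal A_k$. By Lemma \ref{lem:continue}, $a\in\cH^0$. As $\varepsilon$
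is arbitrary, (1) follows.

\subsubsection*{Statement (2)}
Fix $\varepsilon\in(0,1/3)$. By (F2) and scale invariance, there is a
finite set of transverse homoclinic parameters $s\in K^u\cap(0,r)$ such
that every non-zero element of $K^u$ is approximated, with relative error
at most $\varepsilon$, by some $\lambda^{-j}s$ with $j\in\Z$. We choose a
similar finite set for $K^s$.

Let $t>0$ be a small element of $\Sigma$. Write it as the sum of an element
of $K^u$ and an element of $BK^s$. Replace a summand by $0$ if it is less
than $\varepsilon t$, and approximate it as above otherwise. We obtain
\[
|t-\hat s-B\hat s'|\le2\varepsilon t,
\]
where $\hat s$ is $0$ or $\lambda^{-j}s$, and $\hat s'$ is $0$ or
$\mu^is'$. The exponents that occur tend to infinity as $t\to0$ and are
$O(\log(1/t))$.

Consider parameters $a$ near $a^*$ with $|v(a)|\le2t$. By \eqref{sgraph},
\eqref{ugraph} and \eqref{drift}, the manifolds $W^s(q_a)$ and $W^u(q_a)$
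contain graphs
\[
u=\varphi_a(w)=\hat s+o(t),\qquad w=\omega_a(u)=\hat s'+o(t),
\]
holomorphic in $a$. When $\hat s$ or $\hat s'$ is $0$, the corresponding
graph is the axis. The function
\[
u\longmapsto U(u,\omega_a(u),a)-\varphi_a\big(W(u,\omega_a(u),a)\big)
\]
differs from $U(u,0,a)$ by $O(t)$ on a fixed disc about $u^-$. So it has a
unique critical point near $u^-$, at distance $O(t)$ from $c(a)$. Its
critical value is holomorphic in $a$, and by \eqref{fold} it equals
\[
v(a)-\hat s-B\hat s'+o(t).
\]
By Rouch\'e's theorem this vanishes at some $a$ with
$|v(a)-t|\le3\varepsilon t$, provided $t$ is small enough. At that
parameter the image under $f_a^N$ of the unstable graph is tangent to the
stable graph. As $\varepsilon$ is arbitrary, (2) follows.
\end{proof}

\subsection{The real parameters}

\begin{proof}[Proof of Theorem \ref{thm:real}]
For large $k$ let
\[
I_k=\mathcal A_k\cap(-\infty,a^*)=[a^*-(1+\eta)r_k,\ a^*-r_k].
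\]
For $a\in I_k$ the map $f_a$ is a complex horseshoe. The set $K_a^{\R}$
contains $q_a$. The hyperbolic splitting at its points is invariant under
complex conjugation, so $K_a^{\R}$ is a hyperbolic set of saddle type for
the real map. It is not all of $K_a$, since by (F1) $f_a$ is not a real
horseshoe. This proves (1).

Given a small $r>0$, let $k$ be the first index with $(1+\eta)r_k\le r$.
Since $\inf r_{k+1}/r_k>0$, we have $r_k\ge r/C$. So $(a^*-r,a^*)$ contains
the interior of $I_k$, which has length at least $\eta r/C$. This proves
(2).

For $a\in I_k$ the set $K_a^{\R}$ is hyperbolic and is the maximal
invariant set of a large square. By structural stability its entropy is a
constant $h_k$ on $I_k$, and $h_k<\log2$ by (F1). At $a^*$ the entropy is
$\log2$. By Katok's theorem \cite{Kat80}, the real map $f$ has locally
maximal hyperbolic sets with entropy arbitrarily close to $\log2$, and each
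of them persists for $a$ near $a^*$. Hence $h_k\to\log2$, and the sequence
$(h_k)$ takes infinitely many values. Entropy is an invariant of
topological conjugacy, so this proves (3).
\end{proof}

\end{document}
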